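\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\PHL}{P_{\mathrm{HL}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pp}{pp}

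\begin{document}

\title[One-dependent four-colourings]{Non-uniqueness of the one-dependent
four-colouring of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holroyd and Liggett constructed a stationary one-dependent proper colouring of
the integers with four colours and conjectured that there is no other. We
disprove this conjecture. We first construct a family of signed solutions to the
equations of one-dependence by a residue calculus on the Riemann sphere. We then
represent some of them as randomly coloured point sets with signed weights, and
show that the negative weights cancel. This yields a continuum of one-dependent
four-colourings, all invariant under reflection and under permutations of the
colours. As an application, the two-dependent three-colouring is not unique
either.
\end{abstract}

\maketitle

\section{Introduction}

A $q$-colouring of the integers is a stationary random sequence with $q$ possible
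values in which neighbouring values always differ. It is $k$-dependent if its
restrictions to sets at distance greater than $k$ are independent. The obvious
way to obtain finite dependence is to apply a local rule to independent random
variables. Not every finitely dependent process arises in this way
\cite{AGKV,BGM}, and no colouring does. Moreover, Schramm showed that there is no
one-dependent three-colouring, see \cite{HSW}. Holroyd and Liggett \cite{HL16}
nevertheless found a one-dependent four-colouring and a two-dependent
three-colouring.

Their discovery has been extended in several directions. There are symmetric
one-dependent colourings with five or more colours \cite{HL15}, colourings built
from Mallows permutations \cite{HHL}, and constructions on other graphs and
subshifts \cite{Ho,Ti,CT}. Finitely dependent processes on $\ZZ$ are finitary
factors of independent ones, see \cite{Sp}. For the two extremal pairs
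$(k,q)=(1,4)$ and $(2,3)$, however, we know of no example in the literature other
than the original one. Holroyd and Liggett conjectured that the one-dependent
four-colouring is unique, and asked whether the two-dependent three-colouring is
\cite[Open problems]{HL16}. The conjecture is natural, since there is little
room: each of the four colours must have density $1/4$, the largest density of
any one-dependent process without adjacent points. We show that uniqueness fails
in both cases.

One-dependence is a system of quadratic equations for the probabilities of finite
words. Our \emph{first goal} is to solve these equations without regard to signs.
We attach a solution to every triple of formal power series. The Holroyd--Liggett
colouring belongs to the exponential series, and its insertion rule turns out to
be a form of Nahm's equations. Multiplying the series corresponds to inserting
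blocks of letters. The tools behind this come from integrable systems: the
dressing method of Zakharov and Shabat \cite{ZS}, the Lax form of Nahm's
equations as used by Hitchin \cite{Hi}, and the refactorisation of quadratic
matrix polynomials as in \cite{MV} and in the discrete Nahm equations \cite{BA}.

Our \emph{second goal} is to prove that some of the new solutions are
non-negative. This cannot be done by continuity, because long alternating words
have factorially small probability in the Holroyd--Liggett colouring. Our
construction resembles that of M\"uller and Richard \cite{MR}, who build a process in two
layers, a random point set and a colouring of that set which is independent at a
distance, and who use this independence to average the colours out. We write our
solution as a point set in $\ZZ$ that carries the Holroyd--Liggett colouring and
whose gaps are filled with signed weights. Because of the signs, the theorems of
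\cite{MR} do not apply. Gaps of bounded
complexity are shown to have non-negative weight. A gap of large complexity is
compared with point sets that subdivide it, and averaging over the colours of the
new points makes this comparison independent of the surroundings. The comparisons
are assembled by an induction of the kind used for the Lov\'asz local lemma,
compare \cite{SS}.

The material is arranged in the following way. Section~\ref{s:signed} introduces
signed colourings and the maps which relate them. Section~\ref{s:points} treats
randomly coloured point sets with signed weights. The main results,
Theorem~\ref{main} and Corollary~\ref{three}, are stated in
Section~\ref{s:appl}. The last three sections contain the proofs.

\section{Signed colourings}\label{s:signed}

\subsection{Colour words and bond words}

We take the Klein four-group $\KK=\{0,1,2,3\}$, with $1+2=3$, as the set of
colours. A word $w=w_0\dots w_n$ is \emph{proper} if adjacent letters differ. It
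is then determined by $w_0$ and its \emph{bond word}
$J=j_1\dots j_n\in\{1,2,3\}^n$, where $j_i:=w_{i-1}+w_i$. We call $0,\dots,n$ the
\emph{sites} of $J$, and $[J]:=j_1+\dots+j_n=w_0+w_n$ its \emph{type}. A
\emph{run} is a maximal constant block of $J$, and $r(J)$ is the number of runs.
The sites of a run, including its two ends, alternate between two colours.

\begin{definition}
A \emph{signed colouring} of \emph{mass} $s$ is a complex-valued function $Q$ on
bond words such that, for all $J,J',J''$ and all $k\in\KK$,
\begin{gather}
Q(\varnothing)=s^2,\qquad \sum_jQ(jJ)=\sum_jQ(Jj)=s\,Q(J),\label{cons}\\
\sum_{j+j'=k}Q(J'jj'J'')=\tfrac14\,Q(J')\,Q(J'').\label{dep}
\end{gather}
\end{definition}

Suppose that $s>0$. Put $P(\varnothing):=1$, put $P(w):=0$ for improper $w$, and
otherwise
\begin{equation}\label{PQ}
P(w):=\frac{Q(J)}{4s^{|J|+2}}.
\end{equation}
These numbers are consistent on both sides and satisfy
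$\sum_cP(wcw')=P(w)P(w')$. So, if $Q\ge0$, they are the cylinder probabilities of
a one-dependent four-colouring. We need the following known result.

\begin{theorem}[Holroyd and Liggett \cite{HL16}]\label{HL}
There is a one-dependent four-colouring whose cylinder probabilities satisfy
$\PHL(w)=\frac1{2(m+1)}\sum_i\PHL(\widehat w_i)$ for every proper word $w$ with
$m\ge1$ letters. Here $\widehat w_i$ is $w$ with its $i$th letter deleted.
\end{theorem}

For distinct colours $a,b,c$ this gives $\PHL(ab)=\frac1{12}$,
$\PHL(abc)=\frac1{32}$, $\PHL(aba)=\frac1{48}$ and $\PHL(abab)=\frac1{240}$.

\subsection{A residue construction}

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and write
$\sigma^J:=\sigma_{j_1}\cdots\sigma_{j_n}$. For a column vector $v\in\CC^2$ let
$v^\perp$ be the row vector with $v^\perp v'=\det(v,v')$. The quadratic forms
$n_j(v):=\frac12v^\perp\sigma_jv$ satisfy
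\begin{equation}\label{null}
n_1\sigma_1+n_2\sigma_2+n_3\sigma_3=vv^\perp .
\end{equation}
Each $n_j$ has two zeros on the projective line, at which $v^\perp dv/n_j$ has
the residues $1$ and $-1$. Let $\Xi$ be the set of these six points. For a zero
$\xi$ of $n_j$ put $n_\xi:=\pm n_j$, with the sign for which the residue at $\xi$
becomes $1$.

A \emph{datum} is a triple $\bh=(h_1,h_2,h_3)$ of formal power series with
constant term $1$. Data are multiplied componentwise. For a zero $\xi$ of $n_j$
we set
\[
E_\xi(\eta):=h_j(\eta/n_\xi)=:1+\sum_{k\ge0}e_{\xi,k}\,\eta^{k+1}.
\]
Fix a chart $v=v_0+\zeta v_1$ with $\det(v_0,v_1)=1$ in which $\infty\notin\Xi$.
Consider families $\psi=(\psi_\xi)_{\xi\in\Xi}$, where
$\psi_\xi=\sum_k\psi_{\xi,k}\kappa^k$ is a polynomial in an indeterminate
$\kappa$ whose coefficients are Laurent series at $\xi$. Rational functions of
$\zeta$ are such families, and they act by multiplication. With
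$\varrho_\xi(\psi):=\sum_ke_{\xi,k}\psi_{\xi,k}$ we define
\[
\la\psi\ra:=\sum_{\xi}\Res_\xi\varrho_\xi(\psi),\qquad
K\psi:=\kappa\psi-\sum_{\xi}\pp_\xi\varrho_\xi(\psi),
\]
where the principal part $\pp_\xi$ is regarded as a rational function.

\begin{proposition}\label{signed}
For every datum $\bh$, the function
\begin{equation}\label{Qh}
Q_\bh(j_1\dots j_n):=\big\la v^\perp K\,n_{j_1}\sigma_{j_1}\,K\cdots
K\,n_{j_n}\sigma_{j_n}\,K\,v\big\ra
\end{equation}
is a signed colouring of mass $s=2\sum_jh_j'(0)$.
\end{proposition}

\subsection{Dressing maps}

We work with formal series in non-commuting variables $X=(X_1,X_2,X_3)$, and put
$L:=\sum_jn_jX_j$.

\begin{definition}
A \emph{dressing} for $\bh$ is a series $\varphi$ with constant term $1$ whose
coefficients are rational functions with poles in $\Xi$, such that
$E_\xi(L)\varphi$ is regular at $\xi$ for every $\xi\in\Xi$. Since $E_\xi(L)$
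commutes with $L$, the series $\varphi^{-1}L\varphi$ has no poles, and so equals
$\sum_jn_jF_j(X)$. We call $F=(F_1,F_2,F_3)$ a \emph{dressing map} for $\bh$. It
is \emph{convergent} if the coefficients of $F$ and $\varphi(\infty)$ grow at
most exponentially with the word length. It is \emph{graded} if each $F_k$
contains only words of type $k$.
\end{definition}

For a graded $F$ we substitute $X_j=x_j\otimes\sigma_j$, with new non-commuting
variables $x_j$. This defines the \emph{weights} $F(J)$ through
\begin{equation}\label{untwist}
F_k(x\otimes\sigma)=\sum_{[J]=k}F(J)\,x^J\otimes\sigma_k,
\end{equation}
and we put $F(J):=0$ if $[J]=0$. Weights and coefficients differ by factors of
modulus one. Dressing maps fix commuting triples. Hence single letters have
weight $1$, and longer constant words have weight $0$.

\begin{lemma}\label{dress}
Every datum has exactly one dressing with $\varphi(\infty)=1$. Write it as
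$1-T_\bh/\zeta+O(\zeta^{-2})$. All other dressings arise from it by right
multiplication with a series that does not depend on $\zeta$.

\textup{(i)} If $F$ and $F'$ are dressing maps for $\bh$ and $\bh'$, then
$F'\circ F$ is one for $\bh\bh'$. If $Z$ is the value at $\infty$ of the dressing
behind $F$, then
\begin{equation}\label{Tcomp}
T_{\bh\bh'}=T_\bh+Z\,(T_{\bh'}\circ F)\,Z^{-1}.
\end{equation}

\textup{(ii)} For a series $T$ with coefficients $T(W)$ let $S_{N,N'}(T;J)$ be
the sum of $T(UJU')\sigma^{UJU'}$ over all $U,U'$ of lengths $N,N'$. Then, for
$N,N'\ge2$,
\begin{equation}\label{S}
S_{N,N'}(T_\bh;J)=s^{N+N'-4}\,Q_\bh(J)\,\la v\ra\la v^\perp\ra .
\end{equation}
The matrix $\la v\ra\la v^\perp\ra$ is non-zero if $s\ne0$. If only one of $N,N'$
is at least $2$, then increasing it by one still multiplies $S_{N,N'}(T_\bh;J)$
by $s$.
\end{lemma}

Let $\Phi_t$ be the flow of Nahm's equations, that is, of
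$\dot X_3=-\ii[X_1,X_2]$ and its cyclic permutations. Under \eqref{untwist} they
become $\dot x_3=x_1x_2+x_2x_1$, and so on. Thus, for graded $F$, the weights of
$F_t:=\Phi_t\circ F$ obey
\begin{equation}\label{nahm}
\partial_tF_t(J)=\sum_{J=J'J''}F_t(J')F_t(J'')\qquad\text{if }[J]\ne0 .
\end{equation}

\begin{proposition}\label{expo}
The map $\Phi_t$ is a graded convergent dressing map for the datum
$\be_t:=(e^{tu/3},e^{tu/3},e^{tu/3})$, which has mass $2t$. For $t>0$ the signed
colouring $Q_{\be_t}$ corresponds to $\PHL$ under \eqref{PQ}.
\end{proposition}

\section{Randomly coloured point sets with signed weights}\label{s:points}

Let $F$ be a real function on bond words, and let $w_0\dots w_n$ be proper with
bond word $J$. We write $F(p,p')$ for the value of $F$ on the part of $J$ between
the sites $p<p'$. We choose a set of sites with activity $\Delta>0$, colour it
according to $\PHL$, and fill its gaps according to $F$. The total weight of $J$
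is
\[
\cZ_\Delta(J):=\sum_{k}\ \sum_{0=p_0<\dots<p_k=n}\Delta^k\,
\PHL(w_{p_0}\dots w_{p_k})\prod_{i=1}^kF(p_{i-1},p_i).
\]
This is related to signed colourings by

\begin{proposition}\label{transfer}
Let $F$ be a graded convergent dressing map with real weights for a datum $\bh$
of positive mass. If $\cZ_\Delta\ge0$ for all large $\Delta$, then
$Q_{\bh\be_t}\ge0$ for all large $t$.
\end{proposition}

We measure weights on the following scale. If $J$ has $r\ge2$ runs, of lengths
$l_1,\dots,l_r$, put
\[
\omega(J):=l_1\,(l_2\cdots l_{r-1})^3\,l_r .
\]
Put $\omega:=1$ on single letters and $\omega:=0$ on longer constant words.

\begin{theorem}[Cancellation of negative weights]\label{cancel}
Assume that $F$ vanishes on words of type $0$, and that there are $c,C>0$ such
that
\begin{enumerate}
\item[(i)] $|F(J)|\le C^{r(J)}\omega(J)$ for all $J$,
\item[(ii)] $F(J)\ge c\,\omega(J)$ whenever $[J]\neq0$ and $r(J)\le200$.
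\end{enumerate}
Then there is $\Delta_0$ such that $\cZ_\Delta(J)\ge0$ for all $J$ and all
$\Delta\ge\Delta_0$.
\end{theorem}

It remains to find a dressing map that satisfies these hypotheses. From now on
\[
h(u):=\Big(\frac{1+u}{1-u}\Big)^2 .
\]

\begin{proposition}\label{weights}
The datum $(h,h,h)$ has a graded convergent dressing map $\Psi$ with real weights
such that $F_t:=\Phi_t\circ\Psi$ has the following properties.
\begin{enumerate}
\item[(i)] For every $t\ge0$ there is $C$ with $|F_t(J)|\le C^{r(J)}\omega(J)$
for all $J$.
\item[(ii)] For every $R$ there are $\tau,c>0$ with $F_\tau(J)\ge c\,\omega(J)$
whenever $[J]\ne0$ and $r(J)\le R$.
\end{enumerate}
\end{proposition}

\begin{remarks}
(i) The constants in Proposition~\ref{weights} depend on $R$. It is therefore
essential that the number $200$ in Theorem~\ref{cancel} does not depend on $c$
and $C$.

(ii) Both results concern runs of arbitrary length, and the same function
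$\omega$ has to appear in the upper and the lower bound.
\end{remarks}

\section{Application to colourings of the integers}\label{s:appl}

\begin{theorem}\label{main}
For every sufficiently large real $s$ there is a stationary one-dependent
four-colouring $P_s$ of $\ZZ$, invariant under reflection and under all
permutations of the colours, with the following property. An alternating word
$abab\dots$ with $m\ge1$ letters has probability $g_{m+1}/(2s^{m+1})$, where
\[
\sum_{m\ge0}g_m\lambda^m=e^{(s-24)\lambda}
\Big(\frac{1+\lambda}{1-\lambda}\Big)^4\big(\lambda+\sqrt{1+\lambda^2}\,\big)^{16}.
\]
In particular,
\[
P_s(abab)=\frac1{240}+\frac7{5s^5}.
\]
Hence these colourings differ from each other and from the Holroyd--Liggett
colouring.
\end{theorem}

\begin{cor}\label{three}
For every sufficiently large real $s$ there is a stationary two-dependent
three-colouring of $\ZZ$ in which the word $aba$ has probability
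$\frac1{15}+\frac{112}{5s^5}$.
\end{cor}

\begin{remarks}
(i) An alternating word with $m$ letters has probability of order $m^3s^{-m}$
under $P_s$, against $1/(2(m+1)!)$ under $\PHL$.

(ii) The proof gives no numerical threshold for $s$. We also make no attempt to
classify all one-dependent four-colourings.
\end{remarks}

\section{Proofs of results in Section~\ref{s:signed}}

\begin{proof}[Proof of Proposition~\ref{signed}]
From $\pp_\xi(\zeta\varrho)=\zeta\pp_\xi\varrho-\Res_\xi\varrho$ we obtain
\begin{equation}\label{rankone}
v^\perp Kv\,\psi=(K\zeta-\zeta K)\psi=\la\psi\ra\cdot1 .
\end{equation}
Also $\la1\ra=s$. Together with \eqref{null} this gives \eqref{cons}.

Say that $\psi$ has degree $d$ if $\psi_{\xi,k}$ is regarded as homogeneous of
degree $d+2k$ in $v$. In \eqref{Qh} the operator $K$ is applied only in degree
$1$, and $\la\cdot\ra$ only in degree $0$. There they do not depend on the chart.
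Indeed, a rational function of degree $-1$ is determined by its principal parts,
and $\varrho\,v^\perp dv$ is a one-form if $\varrho$ has degree $-2$. So, if
$\gamma\in SL_2(\CC)$ preserves the family $(E_\xi)$, we may replace $v$ by
$\gamma v$ in all multipliers of such an expression. This applies to
$\gamma=\ii\sigma_k$, for which $(\gamma v)^\perp=v^\perp\gamma^{-1}$ and
$n_j(\gamma v)\sigma_j=\gamma\,n_j(v)\sigma_j\gamma^{-1}$. Taking $k\ne l$, we
find that
\begin{equation}\label{odd}
\big\la v^\perp K\,n_{j_1}\sigma_{j_1}K\cdots n_{j_n}\sigma_{j_n}K\,\sigma_l\,v\big\ra=0,
\qquad l=1,2,3,
\end{equation}
since the left-hand side equals its own negative.

The characters $\chi_l$ of $\KK$ are given by
$\sigma_l\sigma_j\sigma_l=\chi_l(j)\sigma_j$, where $\sigma_0:=1$. Summing
$\chi_l(j+j')Q_\bh(J'jj'J'')$ over $j,j'$ produces the factor
$\sigma_lv\,(v^\perp Kv)\,v^\perp\sigma_l$ in \eqref{Qh}. By \eqref{rankone} and
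\eqref{odd}, the sum is $Q_\bh(J')Q_\bh(J'')$ for $l=0$ and vanishes otherwise.
Fourier inversion on $\KK$ gives \eqref{dep}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{dress}]
A dressing with $\varphi(\infty)=1$ is the same as a solution of
$\varphi=1-\sum_\xi\pp_\xi\big((E_\xi(L)-1)\varphi\big)$, and this equation
determines $\varphi$ degree by degree. If $\varphi'$ is another dressing, then
$\varphi^{-1}\varphi'$ has no poles and is constant in $\zeta$.

(i). If $\varphi,\varphi'$ are the dressings behind $F,F'$, then
\[
E_\xi(L)E'_\xi(L)\,\varphi\cdot(\varphi'\circ F)
=E_\xi(L)\varphi\cdot\big((E'_\xi(L)\varphi')\circ F\big)
\]
is regular at $\xi$. So $\varphi\cdot(\varphi'\circ F)$ is a dressing for
$\bh\bh'$ with map $F'\circ F$. For \eqref{Tcomp}, take $\varphi'(\infty)=1$,
multiply by $Z^{-1}$ on the right and expand at $\infty$.

(ii). Let $\varphi(\infty)=1$ and $\psi:=\sum_k\kappa^kL^k\varphi$. Then
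$\varrho_\xi(L\psi)=(E_\xi(L)-1)\varphi$, so that $KL\psi=\psi-1$ and
$T_\bh=\la L\psi\ra$. Hence
$T_\bh(j_1\dots j_n)=\la n_{j_1}Kn_{j_2}\cdots Kn_{j_n}\ra$. The formulae now
follow from \eqref{null} and \eqref{rankone}, and
$\la v\ra=sv_0+\la\zeta\ra v_1$ is non-zero if $s\neq0$.
\end{proof}

For data of the form $(h_1,1,1)$ we use the second chart
$v=(1+z,z-1)^{\mathsf T}/\sqrt2$. In it $n_1=z$, $n_2=\ii(1+z^2)/2$ and
$n_3=(1-z^2)/2$. With $X_\pm:=(\ii X_2\pm X_3)/2$ we put
\begin{equation}\label{uM}
u:=L/n_1=X_1+X_+/z+X_-z,\qquad M:=X_-z-X_+/z .
\end{equation}
Then $E_\xi(L)$ equals $h_1(u)$ at $z=0$ and $h_1(-u)$ at $z=\infty$. Cyclic
permutations of the Pauli matrices are induced by elements of $SU(2)$. So results
for $(h_1,1,1)$ carry over to $(1,h_1,1)$ and $(1,1,h_1)$ by cyclic relabelling.

\begin{proof}[Proof of Proposition~\ref{expo}]
Nahm's equations are equivalent to $\dot u=[u,M]$. Let $u_t,M_t$ be the values
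along the flow, and solve $\dot\varphi=\varphi M_t$ with initial value $1$. Then
$u_t=\varphi^{-1}u\varphi$ and
$\partial_t(e^{\pm tu}\varphi)=e^{\pm tu}\varphi\,(M_t\pm u_t)$. As $M_t+u_t$ is
regular at $z=0$ and $M_t-u_t$ at $z=\infty$, the map $\Phi_t$ is a dressing map
for $(e^{tu},1,1)$. It is graded and convergent, because it solves a graded
polynomial differential equation. The first assertion follows by cyclic
relabelling and Lemma~\ref{dress}(i).

Write $T_t,Q_t$ for $T_{\be_t},Q_{\be_t}$. Apply \eqref{Tcomp} with
$\bh=\be_\varepsilon$ and $\bh'=\be_t$, and differentiate at $\varepsilon=0$. Up
to a linear term, $\partial_tT_t$ is the commutator of a linear series with
$T_t$, plus the derivative of $T_t$ along Nahm's vector field. In the variables
$x$, the coefficient of a word in this derivative is the sum of the coefficients
of $T_t$ at all words obtained by replacing two adjacent distinct letters by
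their sum.

Apply $S_{3,3}(\,\cdot\,;J)$ with $n:=|J|\ge1$, and use \eqref{S} and the fact
that the part of $T_t$ of degree $k$ is proportional to $t^k$. The commutator and
the replacements inside $U$ or $U'$ contribute multiples of $Q_t(J)$ by matrices
that do not depend on $J$. The replacement at the left end of $J=j_1J^-$
contributes $s\,(sQ_t(J^-)-Q_t(J))\la v\ra\la v^\perp\ra$, and similarly at the
right end. We obtain
\[
(n+c)\,Q_t(J)=t\sum_iQ_t(\widehat J_i),
\]
where $c$ does not depend on $J$, and $\widehat J_i$ runs over the bond words of
those $\widehat w_i$ that are proper. Summing over $|J|=1$ gives $c=2$. Since
$s=2t$, this is the recursion of Theorem~\ref{HL}.
\end{proof}

\section{Proofs of results in Section~\ref{s:points}}

In this section $c$ and $C$ denote positive constants which may change from line
to line. They never depend on the word under consideration.

\subsection{From point sets to signed colourings}

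\begin{proof}[Proof of Proposition~\ref{transfer}]
Put $x_1=x_2=x_3=x$ in \eqref{untwist}, so that $F_k=y_k(x)\sigma_k$. By
\eqref{null} we have $L^2=0$, and hence $\sum_kn_k^2y_k^2=0$. Up to a factor, the
only linear relation among the $n_k^2$ is $\sum_kn_k^2=0$. Therefore
$y_1=y_2=y_3=:y$, and $y(x)=x+O(x^2)$.

Let $\Delta:=2t$ and fix $J\ne\varnothing$. Consider decompositions of words
$UJU'$ into blocks $J_1,\dots,J_k$, each of which meets $J$. Let $R_x(J)$ be the
sum of $x^{|U|+|U'|}Q_{\be_t}([J_1]\dots[J_k])\prod_iF(J_i)$ over all of them. A
further block on either side, summed over all its values, contributes the factor
$\Delta y$ by \eqref{cons}. So Proposition~\ref{expo} gives
\begin{equation}\label{abel}
4\Delta^2\sum_{U,U'}x^{|U|+|U'|}\cZ_\Delta(UJU')=\frac{R_x(J)}{(1-\Delta y(x))^2}.
\end{equation}
Since $F$ is convergent, there is a disc about $0$, independent of $J$ and $t$,
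on which $y$ is injective and all sums over words of $F$ or $Z^{\pm1}$ converge.
For large $t$ the function $1-\Delta y$ has exactly one zero $x_*$ in this disc,
and $x_*>0$. The series \eqref{abel} has non-negative coefficients and converges
for $|x|<x_*$. Hence $R_{x_*}(J)\ge0$.

Now apply $\sum_{N,N'\ge0}x^{N+N'}S_{N,N'}(\,\cdot\,;J)$ to \eqref{Tcomp} with
$\bh'=\be_t$. By Lemma~\ref{dress}(ii) the left-hand side becomes a rational
function whose only pole is $1/s$, where $s$ is the mass of $\bh\be_t$. The
coefficient of the double pole is $Q_{\bh\be_t}(J)$ times a fixed non-zero
matrix. The term $T_\bh$ is holomorphic on the disc, if that is small enough. In
the last term, the blocks entirely to the left of $J$ and those entirely to its
right give two geometric series in $\Delta y$. So this term is meromorphic with a
pole at most at $x_*$. A double pole comes only from terms with at least two such
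blocks on each side. By \eqref{S} its coefficient is $R_{x_*}(J)$ times a matrix
that does not depend on $J$.

For large $t$ the point $1/s$ lies in the disc. Since
$\sum_jQ_{\bh\be_t}(j)=s^3>0$, we conclude that $x_*=1/s$ and that
$Q_{\bh\be_t}$ is a positive multiple of $R_{x_*}$.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{weights}\textup{(i)}]
\emph{Step 1: the map.} We use the notation \eqref{uM}. A dressing $\varphi$ for
$(h,1,1)$ is the same as a factorisation $h(u)^2=g_0g_\infty^{-1}$, with
$g_0=h(u)\varphi$ regular at $z=0$ and $g_\infty=h(-u)\varphi$ regular at
$z=\infty$. Its map sends $u$ to $g_0^{-1}ug_0=g_\infty^{-1}ug_\infty$. Let
$\Psi_1$ be the map of the unique dressing for which
\begin{equation}\label{gauge}
Y_*:=\tfrac12\big(h(-X_1)\,g_0(0)+h(X_1)\,g_\infty(\infty)\big)
\end{equation}
equals $1$. Changing the signs of $X_2,X_3$ turns $u(z)$ into $u(-z)$, and
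changing those of $X_1,X_2$ turns it into $-u(1/z)$. Both changes respect the
normalisation, so $\Psi_1$ is graded. The construction is real in the variables
$X_1,\ii X_2,X_3$, and $\sigma_1,\ii\sigma_2,\sigma_3$ are real matrices, so the
weights are real. Define $\Psi_2,\Psi_3$ by cyclic relabelling, and put
$\Psi:=\Psi_3\circ\Psi_2\circ\Psi_1$.

The factorisation can be carried out in elementary steps. If $G$ solves
\begin{equation}\label{G}
G+X_-G^{-1}X_+=1+X_1,
\end{equation}
then $1+u=g_0g_\infty^{-1}$ with $g_0=(G+X_-z)D^{-1}$ and
$g_\infty^{-1}=D(1+G^{-1}X_+/z)$, for any invertible $D$ that does not depend on
$z$. Replacing $u(z)$ by $-u(1/z)$ gives a mirror step, which factorises
$(1-u)^{-1}$. We perform four steps of each kind, each on the output of the
previous one, and multiply the factors. This factorises $h(u)^2$. Conjugating the
output by the resulting $Y_*$ gives $\Psi_1$. With $D=1$, and since \eqref{G} is
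an analytic fixed point equation, we see that $\Psi_1$ is convergent.

\emph{Step 2: triangular matrices.} Let $J=a_1^{l_1}\dots a_r^{l_r}$ have $r\ge2$
runs. Take for $X_j$ the $r\times r$ matrix with entries $\lambda_i$ at $(i,i)$
and $1$ at $(i-1,i)$ whenever $a_i=j$, and zeros elsewhere. Then $|F_t(J)|$ is
the modulus of the coefficient of
$\lambda_1^{l_1}\lambda_2^{l_2-1}\cdots\lambda_r^{l_r-1}$ in the $(1,r)$ entry of
a component of $F_t(X)$. The diagonal triples $q_i:=\lambda_ie_{a_i}\in\CC^3$ are
unchanged by all our maps. All matrices below are holomorphic for
$|\lambda_i|<1$. Put
\begin{gather*}
\rho_i:=\sqrt{1+\lambda_i^2},\qquad \theta_i:=\frac{\lambda_i}{1+\rho_i},\qquad
\nu_i:=(1-|\theta_i|)^{-2},\\
\gamma_{ij}:=\min\big\{|q_i-q_j|^{-1},\nu_i^{1/2},\nu_j^{1/2}\big\}\ge\tfrac12 .
\end{gather*}
Since $1-|\theta_i|^4=4\operatorname{Re}\rho_i/|1+\rho_i|^2$ and
$|\arg\rho_i|\le\pi/4$, we have $\nu_i\le C|1+\lambda_i^2|^{-1}$.

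Given functions $W_i\ge c$ of $\lambda_i$, let $\cB(W)$ be the class of upper
triangular matrices $Y$ with bounded diagonal and
\[
|Y_{ij}|\le C^{j-i}\,W_iW_j\prod_{i<k<j}W_k^2\nu_k\qquad(i<j),
\]
uniformly in $J$ and $\lambda$. Define $\cB^\gamma(W)$ by allowing an extra
factor $\gamma_{ij}$. A product of two or more off-diagonal entries along a chain
of indices obeys the bound without this factor, because
$\gamma_{ik}\gamma_{kj}\le\nu_k$. Hence both classes are closed under sums,
products and inversion of unipotent matrices. Moreover
\begin{equation}\label{conj}
X_j\in\cB(W),\quad Y\in\cB^\gamma(W)\text{ unipotent}\quad\Longrightarrow\quad
Y^{-1}X_jY\in\cB(W),
\end{equation}
for any triple $X$ with diagonal $(q_i)$. Indeed,
$Y^{-1}X_jY=X_j+Y^{-1}[X_j,Y]$, and in the $(i,k)$ entry of the commutator
$Y_{ik}$ is multiplied by a component of $q_i-q_k$.

\emph{Step 3: one elementary step.} Let the input lie in $\cB(W)$. The diagonal
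entries of $G$ are $G_i=1+\lambda_i$ if $a_i=1$, and $G_i=(1+\rho_i)/2$
otherwise. Choose $D:=\operatorname{diag}(G_i^{1/2})$, put
$W_i':=W_i|G_i|^{-1/2}$, and write $\widehat Y:=D^{-1}YD^{-1}$. Then \eqref{G}
reads
\begin{equation}\label{Ghat}
\widehat G+\widehat X_-\widehat G^{-1}\widehat X_+=D^{-1}(1+X_1)D^{-1}.
\end{equation}
Here $\widehat G$ is unipotent, and $\widehat X_\pm$ and the right-hand side lie
in $\cB(W')$. The diagonal entries $(\alpha_i,\beta_i)$ of
$(\widehat X_+,\widehat X_-)$ are $(0,0)$, $(\ii\theta_i,\ii\theta_i)$ and
$(\theta_i,-\theta_i)$ for $a_i=1,2,3$, respectively. In the $(i,j)$ entry of
\eqref{Ghat} the unknown $\widehat G_{ij}$ has the coefficient
$1-\beta_i\alpha_j$. We claim that
\begin{equation}\label{small}
|1-\beta_i\alpha_j|^{-1}\le C\gamma_{ij}.
\end{equation}
This is clear if $a_i$ or $a_j$ is $1$. If $\{a_i,a_j\}=\{2,3\}$, then
$\beta_i\alpha_j=\pm\ii\theta_i\theta_j$ stays away from $1$, because on the
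closed disc $|\theta|=1$ only when $\theta=\pm\ii$. If $a_i=a_j\ne1$, then
$|1-\beta_i\alpha_j|\ge1-\min\{|\theta_i|,|\theta_j|\}$. In this case
$G_i(1+\alpha_i\beta_i)=1$ also gives
\[
\tfrac12|q_i-q_j|=|G_i\alpha_i-G_j\alpha_j|
=|G_iG_j|\,|\alpha_i-\alpha_j|\,|1-\beta_i\alpha_j| .
\]
This proves \eqref{small}.

We solve \eqref{Ghat} by induction on $j-i$. The remaining terms are entries of
matrices in $\cB(W')$, or products of at least two shorter entries along a chain.
After division by the weights, the entries of $\widehat G$ are thus dominated by
sums over plane trees with $j-i$ leaves and a constant factor per vertex. These
grow at most exponentially, and so $\widehat G\in\cB^\gamma(W')$.

For $|z|\le1/2$ it follows that $g_0=D(\widehat G+\widehat X_-z)=D'Y$, where
$D':=D\operatorname{diag}(1+\beta_iz)$ and $Y\in\cB^\gamma(W')$ is unipotent.
Conjugation by $D'$ maps $\cB(W)$ into $\cB(W')$, and likewise for $\cB^\gamma$.
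By \eqref{conj}, used at three values of $z$, the output lies in $\cB(W')$. The
same holds for the mirror step, with $1-\lambda_i$ in place of $1+\lambda_i$.

\emph{Step 4: conclusion.} After the eight steps the output lies in $\cB(W'')$,
where $W_i''=W_i|1-\lambda_i^2|^{-2}$ if $a_i=1$, and $W_i''=W_i$ otherwise. Let
$X_1^0$ be the diagonal part of $X_1$. Moving all diagonal factors to the left,
we find for the total factors that $g_0(0)=h(X_1^0)Y_0$ and
$g_\infty(\infty)=h(-X_1^0)Y_\infty$, with unipotent
$Y_0,Y_\infty\in\cB^\gamma(W'')$.

Next, expand $h(-X_1)=(2(1+X_1)^{-1}-1)^2$ along chains. Each index $k$ with
$a_k=1$ receives at most two factors $(1+\lambda_k)^{-1}$. At the right end of
the chain these are cancelled by $h(\lambda_k)$, which brings in
$(1-\lambda_k)^{-2}$. So $h(-X_1)h(X_1^0)\in\cB(W'')$, and similarly with the
opposite signs. Thus $Y_*$ in \eqref{gauge} is a unipotent element of
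$\cB^\gamma(W'')$. By \eqref{conj}, $\Psi_1$ maps $\cB(W)$ into $\cB(W'')$.

Our input lies in $\cB(1)$. Hence $\Psi(X)\in\cB(W)$ with
$W_i=|1-\lambda_i^2|^{-2}$ for all $i$. The flow $\Phi_t$ preserves this class,
since the derivative of an entry consists of a linear term with bounded
coefficients and of products of two shorter entries. Finally we apply Cauchy's
formula on the circles $|\lambda_i|=1-1/(l_i+1)$. The integral of $W_i$ is at
most $Cl_i$, and that of $W_i^2\nu_i$ is at most $Cl_i^3$.
\end{proof}

\subsection{The lower bound}

Inequalities between power series are understood coefficientwise. Fix letters
$a,b$. Let $U_t$ be the $3\times3$ matrix whose $(k,j)$ entry is the sum of
$F_t(a^pjb^q)\lambda^p\mu^q$ over all $p,q\ge0$ for which the word has type $k$.
Let $R_a$ be the matrix that annihilates $e_a$ and exchanges the other two basis
vectors. Then \eqref{nahm} gives
\[
\partial_tU_t=\Lambda U_t,\qquad \Lambda:=\lambda R_a+\mu R_b .
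\]

\begin{lemma}\label{linear}
For all large $t$ we have
$\Lambda U_t\ge c\,(1-\lambda^2)^{-2}(1-\mu^2)^{-2}\Lambda e^{t\Lambda}$.
\end{lemma}

\begin{proof}
We first compute $\Lambda U_0$. The matrix $U_0$ is obtained by applying $\Psi$
to block triangular matrices with diagonal blocks $\lambda\sigma_ae_a$ and
$\mu\sigma_be_b$. After diagonalising $\sigma_a$ and $\sigma_b$, it suffices to
consider triples of triangular $2\times2$ matrices with diagonal
$q=\lambda e_a$, $q'=\mu e_b$ and corner $\delta\in\CC^3$, for small generic
$\lambda,\mu$.

Let $\varphi_q$ be the value of a dressing at the scalar triple $q$. The corner
entry of $L\varphi=\varphi\sum_jn_jF_j$ shows that the dressing map multiplies
the value of $\sum_j\delta_jn_j$ at either zero of $\sum_j(q_j-q'_j)n_j$ by
$\varphi_{q'}/\varphi_q$. If the zero lies in $\Xi$, one uses $E_\xi(L)\varphi$
in place of $\varphi$. Nahm's equations $\dot u=[u,M]$ show that these two
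functionals of $\delta$ are left eigenvectors of $\Lambda$, with eigenvalues
$\vartheta=M_{q'}-M_q$. Their common kernel is spanned by $q-q'$ and is
annihilated by $\Lambda$. Therefore $\Lambda U_0$ is determined by the multiplier
as a function of $\vartheta$.

Put $\rho:=\sqrt{1+\lambda^2}$ and $\rho':=\sqrt{1+\mu^2}$, and consider
$\Psi_1$. If $a=1$, then $\varphi_q=1$ and $M_q=0$. Otherwise, in the notation of
Step~3 above, $1\pm u=G(1\pm\alpha/z)(1\pm\beta z)$ and
$\rho\pm M_q=G(1\mp\alpha/z)(1\pm\beta z)$. It follows that
\begin{equation}\label{scalar}
\varphi_q=\Big(\frac{\rho+M_q}{\rho-M_q}\Big)^2,\qquad \rho^2-M_q^2=1-u^2,
\end{equation}
where the normalisation $Y_*=1$ is satisfied. At the zeros in question $u$ has
the same value for $q$ and $q'$. So the multiplier of $\Psi_1$ is
\[
\Big(\frac{\rho'+\vartheta}{\rho'-\vartheta}\Big)^2,\qquad
\Big(\frac{\rho+\vartheta}{\rho-\vartheta}\Big)^2,\qquad
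\Big(\frac{\rho'+M_{q'}}{\rho+M_q}\Big)^4
=\Big(\frac{\rho+\rho'+\vartheta}{\rho+\rho'-\vartheta}\Big)^4
\]
in the cases $a=1\ne b$, $a\ne1=b$ and $a\ne1\ne b$, respectively. For $a=b=1$ it
is $(h(\mu)/h(\lambda))^{\pm1}$ at $\vartheta=\pm(\mu-\lambda)$.

Let $a\ne b$. Then $\vartheta=\pm d$ with $d^2:=\lambda^2+\mu^2$, and the
multiplier of $\Psi$ at $\vartheta=d$ is $\Theta^2$, where
\[
\Theta:=\frac{H}{(1-\lambda^2)(1-\mu^2)},\qquad
H:=\frac{(\rho+d)^2(\rho'+d)^2(\rho+\rho'+d)^4}{4(1+\rho\rho')^2}.
\]
Consider expressions $A+Bd$ with power series $A,B$ in $\lambda^2,\mu^2$. Call
such an expression non-negative if $A$ and $B$ are; this property is preserved by
products. If $e^{td}\Theta^2=A+Bd$, then $\Lambda U_t=A\Lambda+B\Lambda^2$. By
squaring, the lemma for $a\ne b$ therefore follows from
\begin{equation}\label{Theta}
e^{td}\,\Theta\ge c\,\frac{e^{td}}{(1-\lambda^2)(1-\mu^2)}
\qquad\text{for all large }t.
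\end{equation}
If $a=b$, the multiplier of $\Psi$ is $(f(\mu)/f(\lambda))^{\pm1}$, where
$f(\lambda):=h(\lambda)(\rho+\lambda)^8$ satisfies $f(-\lambda)=1/f(\lambda)$.
This means that $\Lambda U_0=\Lambda f(\lambda R_a)f(\mu R_a)$. Since $f$ is the
value of $\Theta^2$ at $\mu=0$, $d=\lambda$, this case also follows from
\eqref{Theta}.

To prove \eqref{Theta}, write $H=H_0+H_1d$. As functions of $(\lambda^2,\mu^2)$,
both $H_0$ and $H_1$ are strictly positive on $[0,1]^2$. They have absolutely
summable coefficients, by Wiener's lemma and because $1+\rho\rho'$ has no zero in
the closed bidisc. Let $V$ be either $\cosh td$ or $d^{-1}\sinh td$, divided by
$(1-\lambda^2)(1-\mu^2)$. It suffices to show that $H_0V\ge cV$ and $H_1V\ge cV$
for large $t$. The coefficients of $V$ are
\[
V_{pq}=\sum_{i\le p,\ j\le q}
\binom{i+j}{i}\frac{t^{2(i+j)+\epsilon}}{(2(i+j)+\epsilon)!},
\qquad\epsilon\in\{0,1\}.
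\]
Let $(i,j)$ be random, with law proportional to these summands. Writing $(i)_k$
for falling factorials, we have
\[
1\ge\frac{V_{p-k,q-l}}{V_{pq}}
=\mathbb E\bigg[\frac{(i)_k(j)_l}{t^{2(k+l)}}
\prod_{m=0}^{k+l-1}\big(4(i+j-m)+4\epsilon-2\big)\bigg].
\]
In particular, all moments of $i/t$ and $j/t$ are bounded. So every sequence
$(t,p,q)$ with $t\to\infty$ has a subsequence along which these ratios converge
to the moments of a limit law of $4(i+j)t^{-2}(i,j)$. This law is carried by
$[0,1]^2$, as its moments are at most $1$. By dominated convergence
$(H_0V)_{pq}/V_{pq}$ tends to an average of $H_0$ over $[0,1]^2$, and likewise
for $H_1$. This proves \eqref{Theta}.
\end{proof}

We also need to cut words without losing a power in $\omega$. Call a run
\emph{inner} if it is neither the first nor the last. If $x$ is a site of an
inner run of length at least $8$, we choose one such run and let the
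\emph{station} of $x$ be the set of sites in its middle half that have the colour
of $x$. Otherwise the station is $\{x\}$.

\begin{lemma}\label{station}
Let $r(J)\ge3$. Suppose that $x=1$, or that $x$ is not a site of the first or the
last run. Then $\sum\omega(J')\omega(J'')\ge c\,\omega(J)$, where the sum is over
the cuts $J=J'J''$ at the sites of the station of $x$.
\end{lemma}

\begin{proof}
In an inner run of length $l\ge8$ the station has at least $l/8$ sites. Each of
them replaces the factor $l^3$ by at least $l^2/16$. In the other cases either
all runs affected have length less than $8$, or a single letter is split off a
first run of length at least $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weights}\textup{(ii)}]
Let $\Omega_t(p):=\sum_{i\le p}(p-i+1)t^i/i!$, which is the coefficient of
$\lambda^p$ in $e^{t\lambda}(1-\lambda)^{-2}$. For $p,t\ge1$ we have
\begin{equation}\label{Omega}
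\begin{gathered}
\Omega_t(p)\ge\max\{p+1,tp\},\qquad \partial_t\Omega_t(p)=\Omega_t(p-1),\\
\Omega_t(p-1)\le\Omega_t(p)\le(t+2)\,\Omega_t(p-1).
\end{gathered}
\end{equation}
In particular $\Omega_{t+1}\le e\,\Omega_t$. We prove the following by induction
on $R\ge2$. There are $c>0$ and $t_0\ge1$ such that
\begin{equation}\label{hyp}
F_t(J)\ge c\,\omega(J)\,\Omega_t(p)/p\qquad(t\ge t_0)
\end{equation}
whenever $[J]\ne0$, $2\le r(J)\le R$, and $p$ is the length of the first or the
last run.

\emph{Words $J=a^pjb^q$.} Let $j\ne a$, $p\ge1$, $q\ge0$ and $[J]\ne0$, so that
$\omega(J)\le p(q+1)$. Let $\epsilon\in\{0,1\}$ be the parity of $q$. For $i$ of
the same parity as $p$, the vector $R_b^\epsilon R_a^ie_j$ equals $e_{[J]}$.
Integrating Lemma~\ref{linear} from a fixed time, and using part (i) at that
time, we obtain
\[
F_t(J)\ge c\,(q+1)\sum_{i\le p,\ i\equiv p\ (2)}(p-i+1)
\frac{t^{i+\epsilon}}{(i+\epsilon)!}\;-\;Cp(q+1).
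\]
The sum is at least $c\,\Omega_t(p)$. Indeed, the terms with $i\le2t$ make up at
least half of $\Omega_t(p)$, and for them raising $i$ by at most two decreases
$t^i/i!$ by a bounded factor only. As $\Omega_t(p)\ge tp$, we get \eqref{hyp} for
large $t$. The last run is treated symmetrically. This settles $R=2$.

\emph{The inductive step.} It remains to treat $J=a^pIb^q$ with $p,q\ge1$ and
$R+1$ runs, where $I$ consists of the inner runs and $|I|\ge2$. Write
$\omega(J)=pq\,\omega_I$ and $f_t(p,q):=F_t(J)$. All arrays in $(p,q)$ are
understood to vanish where $[J]=0$ or $pq=0$. By \eqref{nahm},
\[
\partial_tf_t=\cK f_t+\Sigma_t,\qquad (\cK f)(p,q):=f(p-1,q)+f(p,q-1),
\]
where $\Sigma_t$ involves only words with at most $R$ runs. So $\Sigma_t\ge0$ for
$t\ge t_0$. Put $B_t(p,q):=\Omega_t(p)\Omega_t(q)\omega_I$.

Call $(p,q)$ \emph{regular} if some site strictly inside $I$ has a colour
different from both end colours $w_0,w_n$. Cutting at its station, and using
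\eqref{hyp} for both pieces, gives $\Sigma_t(p,q)\ge cB_t(p,q)$.

Suppose that $(p,q)$ is not regular. The first site strictly inside $I$ has a
colour outside $\{w_0,w_0+a\}$, so this colour is $w_n$. Likewise, the last such
site has colour $w_0$. If $p\ge2$, it follows that $(p-1,q)$ has non-zero type
and is regular. If $p=1$, the sites $1,2,3$ have the colours $w_0+a,w_n,w_0$, so
that the first run of $I$ has length one. Then $\Sigma_t(1,q)$ contains the term
$F_t(Ib^q)\ge c\,\Omega_t(q)\omega_I$. In all cases \eqref{Omega} yields
\[
(1+\cK)\Sigma_t\ge\frac ct\,B_t\qquad(t\ge t_0).
\]

By part (i) we have $e^{(t'+1-t_0)\cK}|f_{t_0}|\le CB_{t'}$. Hence, for
$t_0\le t'\le t-1$,
\[
e^{(t-t')\cK}\Sigma_{t'}\ge e^{(t-t'-1)\cK}(1+\cK)\Sigma_{t'}
\ge\frac c{t'}\,e^{(t-t_0)\cK}|f_{t_0}| .
\]
Choose $t_1$ with $c\log(t_1/t_0)\ge1$. In Duhamel's formula, the integral over
$[t_0,t_1]$ then outweighs the initial term, and so
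\[
f_t\ge\int_{t_1}^te^{(t-t')\cK}\Sigma_{t'}\,dt'\ge0\qquad(t\ge t_1+1).
\]
For regular $(p,q)$ this gives $f_t(p,q)\ge cB_t(p,q)$, and hence \eqref{hyp}.
For the other pairs we now have
$\partial_tf_t(p,q)\ge c\,\Omega_t(p-1)\Omega_t(q)\omega_I$. Integration over
$[t_1+1,t]$ gives \eqref{hyp} for the first run when $t$ is large, and
integration over $[t-1,t]$ gives it for the last run. No constant depends on $I$.
\end{proof}

\subsection{Cancellation}

\begin{proof}[Proof of Theorem~\ref{cancel}]
\emph{Step 1: averaging over colours.} On functions $\psi$ of colour words put
$(A_a\psi)(w):=\psi(wa)$ and $\pi(\psi):=\psi(\varnothing)$. Let $\one:=\PHL$, so
that $\PHL(w_0\dots w_n)=\pi A_{w_0}\cdots A_{w_n}\one$. Let $\cC$ be the
pointwise closed convex cone generated by $\one$ and all vectors
$A_{w_0}\cdots A_{w_n}\one$. We order vectors, functionals and operators on its
linear span by means of $\cC$. On this span $A_a^2=0$, and one-dependence says
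that $\sum_aA_a=\Pi:=\one\pi$.

Put $B_d:=\Pi-A_d\ge0$, $r_d:=\one-2A_d\one$ and $\ell_d:=\pi-2\pi A_d$. Then
\begin{equation}\label{eigen}
B_d\one=\tfrac12(\one+r_d),\quad B_dr_d=\tfrac12r_d,\quad
\pi B_d=\tfrac12(\pi+\ell_d),\quad \ell_dB_d=\tfrac12\ell_d .
\end{equation}
So $r_d=\lim_n2^nn^{-1}B_d^n\one\ge0$, and similarly $\ell_d\ge0$. We also have
\begin{equation}\label{BB}
B_dB_{d'}=\tfrac12(r_d\pi+\one\ell_{d'})+A_dA_{d'},\qquad
B_dr_{d'}=\tfrac12r_d+2A_dA_{d'}\one .
\end{equation}
Together with $A_dr_d=A_d\one$ and $B_dA_d\one=\one/4$, these identities give
\begin{equation}\label{same}
B_d^j\ge c^jB_d^2,\qquad A_dB_d^j\ge c^jA_d\Pi,\qquad
B_d^iA_dB_d^j\ge c^{i+j}\Pi,\qquad \Pi\le2B_d^2+2A_d\Pi
\end{equation}
for $i\ge1$ and $j\ge2$. Moreover,
\begin{equation}\label{diff}
B_{d_1}\cdots B_{d_N}\ge c^N\Pi\qquad
\text{if $d_i\ne d_{i+1}$ for some $3\le i\le N-2$.}
\end{equation}
To see this, work from the right. By \eqref{BB} we have
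$B_{d_{i+1}}\cdots B_{d_N}\ge c^Nr_{d_{i+1}}\pi$, and $B_{d_i}$ maps
$r_{d_{i+1}}$ to at least $2A_{d_i}A_{d_{i+1}}\one$. The next two factors are at
least $\frac12\one\ell_{d_{i-1}}$, and
$\ell_{d_{i-1}}A_{d_i}A_{d_{i+1}}\one\ge\frac1{12}-\frac2{32}>0$. The remaining
factors satisfy $B_d\one\ge\one/2$.

\emph{Step 2: the induction.} Fix $w_0\dots w_n$. Define functionals
\[
Z_0:=\pi A_{w_0},\qquad Z_p:=\Delta\sum_{p'<p}F(p',p)\,Z_{p'}A_{w_p},
\]
so that $\cZ_\Delta(J)=Z_n\one$. Call a step $p'<p$ \emph{short} if the bond word
between its ends has at most $200$ runs, and \emph{long} otherwise. Let $Z_p^+$
be the part of $Z_p$ in which $(p',p)$ is short. We prove by induction on $p$
that
\begin{equation}\label{goal}
\Delta\sum_{(p',p)\text{ long}}|F(p',p)|\,Z_{p'}A_{w_p}\le\tfrac12Z_p^+ .
\end{equation}
Since short steps have non-negative weight, this gives $Z_p\ge Z_p^+/2\ge0$, and
the theorem follows.

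The \emph{weight} of a path $p_0<\dots<p_k=p$ is the operator
$\prod_{i=1}^k|F(p_{i-1},p_i)|A_{w_{p_i}}$. Use $Z_{p'}\ge Z_{p'}^+/2$ repeatedly
for $p'<p$, and average over the number $k$ of steps with the factors $2^{-k}$.
This shows that
\begin{equation}\label{low}
Z_p^+\ge\sum_{p_0<p}Z_{p_0}\sum(\Delta/4)^k\cdot\text{weight},
\end{equation}
where the inner sum is over all paths from $p_0$ to $p$ with only short steps. On
the left-hand side of \eqref{goal} we expand $Z_{p'}$ twice. This bounds it by
\begin{equation}\label{up}
\Delta^3\sum_{p_0<p}Z_{p_0}\sum\text{weight},
\end{equation}
for $\Delta\ge1$. Here the inner sum is over paths from $p_0$ to $p$ whose last
step is long and which have three steps, or at most three if $p_0=0$. We compare
\eqref{low} and \eqref{up} for each $p_0$ separately.

\emph{Step 3: the comparison.} Let $I$ be the bond word between $p_0$ and $p$,
with $r>200$ runs. By hypothesis (i), the scalar factors in the inner sum of
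\eqref{up} add up to at most $C^r\omega(I)$. Indeed, the cuts in an inner run of
length $l$ contribute at most $C\sum_jj(l-j)\le Cl^3$, and constant pieces
contribute only if they are single letters.

Put $N:=\lfloor r/10\rfloor-1$. For $1\le i\le N$, let the $i$th \emph{window}
consist of the site between the runs $10i$ and $10i+1$ of $I$ and its two
neighbours. These sites have three different colours. Let $d_i$ be the fourth.
Given a set of windows, we form paths by choosing a site in each window and then
a site in its station. In all cases below the steps are short. A choice that
gives two consecutive points the same colour yields zero after multiplication by
$Z_{p_0}$. For every other choice all steps have non-zero type. So, by hypothesis
(ii) and repeated use of Lemma~\ref{station}, these paths contribute at least
\[
c^r\,\omega(I)\,\Delta^k\,Z_{p_0}\Big(\prod_iB_{d_i}\Big)A_{w_p}
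\]
to \eqref{low}, the product being over the chosen windows.

If $d_3,\dots,d_{N-1}$ are not all equal, we use all windows. By \eqref{diff} the
product is at least $c^r\Pi$, and $\Pi=\Pi^2$ dominates the product $A_aA_{a'}$
of the two intermediate colours of any path in \eqref{up}.

Now let $d_3=\dots=d_{N-1}=d$. We use only these windows and obtain $c^rB_d^2$
from \eqref{same}. This dominates $c^rA_aA_{a'}$ unless $d\in\{a,a'\}$. If a path
with an intermediate colour $d$ occurs in \eqref{up}, we use a second family of
paths as well. Let $x$ be the first site after $p_0$ with colour $d$. There are
more than $200$ runs between $x$ and $p$. We drop the at most two windows within
five runs of $x$, and add a point from the station of $x$. This gives the
operator $B_d^iA_dB_d^j$ with $i\ge0$ and $j\ge2$. Lemma~\ref{station} applies to
$x$ unless $i=0$ and $w_{p_0}=d$, and in that case $Z_{p_0}A_d=0$, so that the
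lower bound holds trivially. By \eqref{same}, the two families together dominate
$c^r\Pi$.

Paths from $p_0=0$ with fewer than three steps are covered too. Their colours
contribute at most $\pi A_{w_p}$, whereas
$Z_0\Pi\ge Z_0B_d^2\ge\frac12(\pi A_{w_0}r_d)\pi\ge\pi/24$.

All the paths we used have $k\ge N-4\ge3+r/20$ steps. Thus the term of $p_0$ in
\eqref{up} is at most $C^r\Delta^{-r/20}$ times the corresponding term in
\eqref{low}. For large $\Delta$ this factor is at most $1/2$ for every $r>200$,
which proves \eqref{goal}.
\end{proof}

\section{Proofs of results in Section~\ref{s:appl}}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\tau$ from Proposition~\ref{weights} with $R=200$. The map $F_\tau$ is a
graded convergent dressing map with real weights for $(h,h,h)\be_\tau$, and it
satisfies the hypotheses of Theorem~\ref{cancel}. By Proposition~\ref{transfer},
the datum $\bh:=(h,h,h)\be_{\tau+t}$ has $Q_\bh\ge0$ for all large $t$. Its mass
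is $s=24+2(\tau+t)$, and \eqref{PQ} defines a one-dependent four-colouring $P_s$.

The three components of $\bh$ agree. So the family $(E_\xi)$ is preserved by
every $\gamma\in SU(2)$ which permutes the Pauli matrices up to sign. Replacing
$v$ by $\gamma v$ in \eqref{Qh} shows that $Q_\bh$ is invariant under
permutations of $\{1,2,3\}$. Together with the translations of $\KK$, these
generate all permutations of the colours.

Let $*$ be the linear anti-automorphism with $X_j^*=-X_j$. As
$E_\xi(-L)=E_\xi(L)^{-1}$, uniqueness in Lemma~\ref{dress} gives
$\varphi^*=\varphi^{-1}$, and so $T_\bh^*=-T_\bh$. The adjugate is the
anti-automorphism of $2\times2$ matrices with $\sigma_j\mapsto-\sigma_j$. Hence
reversing $J$ replaces the left-hand side of \eqref{S} with $N=N'$ by minus its
adjugate. This leaves it unchanged, because $\la v\ra\la v^\perp\ra$ has trace
zero. So $P_s$ is invariant under reflection.

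Finally we compute $Q_\bh(1^n)$, for an arbitrary datum. Write
$v=\beta v_-+\alpha v_+$, where $\sigma_1v_\pm=\pm v_\pm$ and
$\det(v_-,v_+)=1$. Then $n_1=\alpha\beta$, and $d\zeta/n_1$ has residue $1$ at
the zero $\xi$ of $\alpha$ and residue $-1$ at the zero $\xi'$ of $\beta$. Adding
\eqref{odd} with $l=1$ to \eqref{Qh} gives
\[
Q_\bh(1^n)=2\big\la(\beta K\alpha)^{n+1}1\big\ra .
\]
Let $\varphi$ be the scalar dressing at $X=\lambda e_1$, normalised so that
$E_{\xi'}(L)\varphi$ has the value $1$ at $\xi'$. Put
$\psi:=\sum_k(\kappa\lambda n_1)^k\varphi$. At each point of $\Xi$, the series
$\varrho(\alpha\psi)=(E(L)-1)\varphi/(\lambda\beta)$ has the same principal part
as the rational function $(1-\varphi)/(\lambda\beta)$, which vanishes at
$\infty$. Therefore $\lambda\beta K\alpha\psi=\psi-1$. By the residue theorem,
$\lambda\la\psi\ra=g(\lambda)-1$, where $g(\lambda)$ is the value of
$E_\xi(L)\varphi$ at $\xi$. Thus
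\[
g(\lambda)=1+s\lambda+\tfrac12\sum_{n\ge0}Q_\bh(1^n)\lambda^{n+2}.
\]
The function $g$ is multiplicative in the datum, and $g'(0)$ is the mass. For
$(h,1,1)$ it equals $h(\lambda)^2$. For $(1,h,1)$ and $(1,1,h)$ we evaluate
\eqref{scalar} at the zeros of $u$, where $M_q=\pm\lambda$, and get
$(\lambda+\sqrt{1+\lambda^2})^8$. The sign of the exponent is fixed by
$g'(0)=8$. For $\be_t$ the logarithm of $\varphi$ is linear in $\lambda$, so that
$g=e^{2t\lambda}$. This is the asserted formula. It gives
$\log g=s\lambda+\frac{14}5\lambda^5+O(\lambda^7)$, and hence
$g_5=\frac{s^5}{120}+\frac{14}5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{three}]
As in \cite{HL16}, we condition on the absence of one colour $d$. Define
$A_a,B_d,r_d,\ell_d$ as in the proof of Theorem~\ref{cancel}, with $P_s$ in place
of $\PHL$. Then \eqref{eigen} and \eqref{BB} remain valid, and $r_d,\ell_d\ge0$.
For a word $w$ with $m$ letters, all different from $d$, let $A_w$ be the product
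of the corresponding operators, and put
\[
P'(w):=2^{m+1}\pi A_wr_d=2^{m+1}\big(P_s(w)-2P_s(wd)\big)\ge0 .
\]
We have $0\le\ell_dA_wr_d\le\ell_dB_d^mr_d=2^{-m}\ell_dr_d=0$. With
\eqref{eigen}, this shows that $P'$ is consistent on both sides, and
$P'(\varnothing)=1$. With \eqref{BB}, it shows that
$\pi A_wB_d^2A_{w'}r_d=\frac12(\pi A_wr_d)(\pi A_{w'}r_d)$, which is
two-dependence of $P'$. By colour symmetry, $P'(aba)=16P_s(abab)$.
\end{proof}

\end{document}
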